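\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Frob}{\mathrm{Frob}}
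\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hgt}{ht}

\title[A prime number theorem in several variables]{Cohomology of spaces of polynomial systems and a prime number theorem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime number theorem for systems of $n$ equations in dimension $n$ over a fixed finite field. If $q$ is large in terms of $n$ alone and $X$ is any geometrically integral projective $n$-fold over $\fq$, then $n$ random hypersurfaces of degree $d\to\infty$ cut $X$ in a single reduced closed point with probability asymptotic to $\kappa(X)/(d^n\deg X)$, for an explicit constant $\kappa(X)>0$. We deduce this from a vanishing theorem for the twisted cohomology of the space of systems, which holds in every characteristic and in a range proportional to the dimension of that space.
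\end{abstract}

\maketitle

\section{Introduction}

The oldest result on the irreducibility of a random equation is due to Gauss: a monic polynomial $f\in\fq[x]$ of degree $d$ satisfies
\begin{equation}\label{gauss}
\Prob(f\text{ is irreducible})=\frac1d+O(q^{-d/2}).
\end{equation}
For one equation in $n\ge2$ variables, Carlitz \cite{Car} showed that the probability tends to $1$ as $d\to\infty$. Charles and Poonen \cite{CP} extended this to hypersurface sections of any geometrically irreducible variety of dimension at least two. Chen \cite{Chen} proved a topological counterpart of Carlitz' theorem, guided by the dictionary between point counts and stable cohomology of Church--Ellenberg--Farb \cite{CEF}.

In these several-variable results the solution set has positive dimension, and reducibility is rare. The problem that behaves like (\ref{gauss}) has as many equations as variables. The solutions then form a finite set, and irreducibility means that Frobenius permutes them in a single cycle.

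\begin{question}\label{q1}
Fix $q$. As $d\to\infty$, how often do $n$ polynomials of degree $d$ in $n$ variables generate a maximal ideal?
\end{question}
\begin{question}\label{q2}
Does the space of such systems satisfy a form of cohomological stability that is strong enough to answer Question \ref{q1}?
\end{question}

We answer both questions for large $q$, on an arbitrary variety. Throughout, $X\subset\PP^m$ is a geometrically integral projective variety of dimension $n\ge2$, not contained in the hyperplane $x_0=0$. Let $X_\infty$ be its intersection with that hyperplane and put $X^\circ=X\setminus X_\infty$. Let $V_j$ be the space of functions on $X^\circ$ given by polynomials of degree at most $j$. Call $F\in V_d^n$ \emph{monic} if the degree $d$ homogenizations of its entries have no common zero on $X_\infty$. For a monic $F$ put
$$A:=F+V_{d-1}^n,\qquad r:=\dim A,\qquad N:=d^n\deg X.$$
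So $A$ is the affine space of systems with the same leading terms as $F$. Each $f=(f_1,\dots,f_n)\in A$ has a finite scheme of solutions $Z(f)\subset X^\circ$, with $N$ points counted with multiplicity. We call $f$ \emph{prime} if $Z(f)$ is the spectrum of a field. For a geometrically integral $n$-fold $Y$ over $\fq$, let
$$\kappa(Y):=\exp\sum_{\nu\ge1}\frac{1-q^{-n\nu}\#Y(\ff_{q^\nu})}{\nu}.$$
The series converges by the Lang--Weil estimate. For example, $\kappa(\Aff^n)=1$ and $\kappa(\PP^n)=\prod_{i=1}^n(1-q^{-i})$.

\begin{thm}\label{pnt}
There are constants $q_0$ and $c>0$, depending only on $n$, such that for every prime power $q\ge q_0$, every $X$ over $\fq$, and every monic $F$ of degree $d$,
$$\frac{\#\{f\in A(\fq): f\text{ is prime}\}}{\#A(\fq)}=\frac{\kappa(X^\circ)}{d^n\deg X}+O_X(q^{-cd}).$$
\end{thm}

For $X^\circ=\Aff^n$, the theorem says that $\fq[x_1,\dots,x_n]/(f_1,\dots,f_n)$ is a field with probability $d^{-n}+O(q^{-cd})$, as in (\ref{gauss}). There is no condition on the characteristic, and $q$ may be prime. Averaging over $F$ gives a Bertini irreducibility theorem in dimension zero.

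\begin{cor}\label{bertini}
Let $q\ge q_0$, and let $H_1,\dots,H_n$ be the zero schemes of independent uniformly random forms of degree $d$ over $\fq$. As $d\to\infty$,
$$\Prob\big(X\cap H_1\cap\dots\cap H_n\text{ is a single reduced closed point}\big)\sim\frac{\kappa(X)}{d^n\deg X}.$$
\end{cor}

We turn to Question \ref{q2}. Let $\pi:\cZ\to A$ be the finite map with fibers $Z(f)$, and put $\cF:=\pi_*\QQ_\ell$, with $\ell$ invertible in the ground field. Let $U\subset A$ be the open set of systems with $N$ distinct solutions. Over $U$ the map $\pi$ is a covering of degree $N$. Hence each partition $\ld\vdash N$ gives a local system $\VV_\ld$ on $U$, through the corresponding irreducible representation of $S_N$.

\begin{thm}\label{van}
For $0<\eps\le1$ there is $\delta>0$, depending only on $n$ and $\eps$, with the following property. Let $X$ be defined over an algebraically closed field, let $d$ be large in terms of $X$ and $\eps$, and let $F$ be monic. Then
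\begin{enumerate}[label=(\alph*)]
\item $H^i(U;\VV_\ld)=0$ when $i<\delta N$ and $\ld$ has at least $\eps N$ parts;
\item $H^i_c(A;\wedge^k\cF)=0$ when $i>2r-\delta N$ and $k\ge\eps N$;
\item the systems with at most $N/2$ distinct solutions have codimension at least $\delta N$ in $A$.
\end{enumerate}
\end{thm}

Over $\CC$, part (a) is a statement in representation stability: in the cohomology of the manifold of systems with $N$ ordered solutions, every irreducible representation occurring below degree $\delta N$ has fewer than $\eps N$ rows. Since $r\sim N/(n-1)!$, this range is a fixed fraction of the dimension. A range of this size is what allows us to keep $q$ fixed.

\begin{rmk}
The Riemann hypothesis for curves is too weak to give Theorem \ref{pnt} directly. General $f_1,\dots,f_{n-1}$ define a curve on which $f_n$ moves in a linear system with $q^{(1+o(1))N/n!}$ members. Weil's theorem counts the prime members with an error of about $q^{N/2}$, which exceeds the number of all members when $n\ge3$. Surfaces are the borderline case for that argument.

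Our $q_0$ is very large, and we prove nothing about Question \ref{q1} for small $q$. Partitions with few parts are also outside the reach of our method.
\end{rmk}

To prove Theorem \ref{van}, we degenerate a system into about $N/e$ systems of bounded degree, each with $e$ solutions. For these the K\"unneth formula gives vanishing in a range proportional to $N$. We cannot compute the nearby cycles of the degeneration. Instead we show that, away from a set of large codimension, they differ from the evident sheaves by Radon transforms of complexes with small support, and that such a difference uses up only part of the range (Sections \ref{pre} and \ref{secvan}). Section \ref{secpnt} contains the arithmetic.

\begin{rmk}[\textbf{Related works}]
The closest result we know is due to Entin \cite{Ent}. He showed that Frobenius acts on the intersection of $n$ random hypersurfaces in $\PP^n$ like a random permutation when the degrees are fixed and $q\to\infty$; see also \cite{BJ}. For fixed $q$, the sieve of Poonen \cite{Poo} and Bucur--Kedlaya \cite{BK} describes the points of small degree on such an intersection, but does not detect primes. Cohomological vanishing has been used to estimate prime and M\"obius sums in function fields of one variable by Sawin \cite{Saw}, Sawin--Shusterman \cite{SS}, Ellenberg--Shusterman \cite{ES}, Ma \cite{Ma} and Gou--Wang--Xu \cite{GWX}. We follow \cite{Saw} in expanding the von Mangoldt function in exterior powers and in using vanishing cycles to bound cohomological degrees.

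The degeneration is Viro's patchworking \cite{Viro}, in the form used by Huber--Sturmfels \cite{HS}. We transfer it to $X$ by initial exponents, as in the theory of Okounkov bodies \cite{LM}. The Radon transform for sheaves is due to Brylinski \cite{Bry}, and the monodromy computation in Lemma \ref{cell} follows Ballico--Hefez \cite{BH}. Lemma \ref{dwork} is an equivariant form of the degree bounds of Bombieri \cite{Bom} and Adolphson--Sperber \cite{AS}. Lemma \ref{core} separates points by partitioning them into independent sets, an idea found in Nagel--Trok \cite{NT}.
\end{rmk}

\section{From cohomology to counting}\label{why}

We write $|Z|$ for the number of geometric points of a finite scheme $Z$. The phrase ``for large $d$'' allows dependence on $X$ and on constants already chosen, but never on $F$. We will often use that $\dim V_j\sim j^n\deg X/n!$.

The scheme $\cZ$ is closed in $X\times A$ and contained in $X^\circ\times A$, which is why $\pi$ is finite. A point of $Z(f)$ has intersection multiplicity one exactly when $Z(f)$ is reduced there \cite[Proposition 7.2]{Ful}, and then $\pi$ is \'etale at that point. Suppose that the ground field is finite and that $Z(f)$ has only one closed point. The degree of this point divides $N$, and it equals $N$ exactly when $f$ is prime.

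For $f$ defined over a finite field, define integers $m_k(f)$ by
$$\sum_{k=0}^N m_k(f)u^k=\det(1-u\,\Frob\mid\cF_f)=\prod_{x\in Z(f)}(1-u^{\deg x}),$$
the product being over closed points. Then
\begin{equation}\label{mk}
m_k(f)=(-1)^k\Tr(\Frob\mid\wedge^k\cF_f)=\sum_{D\subset Z(f),\ |D|=k}\mu(D),
\end{equation}
where $D$ runs over Galois-stable sets of geometric points and $\mu(D)$ is $-1$ to the number of orbits. The von Mangoldt function
\begin{equation}\label{Lambda}
\Lambda(f):=-\sum_k k\,m_k(f)
\end{equation}
equals $\deg x$ if $Z(f)$ has just one closed point $x$, and vanishes otherwise.

We will average $m_k$ by the first formula in (\ref{mk}) when $k>\eps N$, and by the second when $k\le\eps N$. In the first range, Theorem \ref{van} bounds the size of the Frobenius eigenvalues, and we must also bound their number. Suppose that $a_\nu=\sum_jn_j\ld_j^\nu$ for all $\nu\ge1$, with finitely many distinct $\ld_j\in\CC^\times$ and nonzero integers $n_j$. Call $\sum|n_j|$ the \emph{length} of the sequence $(a_\nu)$. The poles of $\sum a_\nu T^\nu$ show that
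\begin{equation}\label{length}
a_\nu=O(y^\nu)\text{ as }\nu\to\infty\quad\Longrightarrow\quad|a_1|\le y\cdot\mathrm{length}(a_\nu).
\end{equation}

The main term will come from the zeta function. Summing over all finite Galois-stable subsets of $X^\circ(\overline{\ff}_q)$, we have
\begin{equation}\label{zeta}
\sum_kb_ku^k:=\sum_D\mu(D)q^{-n|D|}u^{|D|}=(1-u)\exp\sum_{\nu\ge1}\big(1-q^{-n\nu}\#X^\circ(\ff_{q^\nu})\big)\frac{u^\nu}{\nu}.
\end{equation}
By Lang--Weil, the last sum converges for $|u|<q^{1/2}$. Therefore
\begin{equation}\label{main}
b_k=O_X(q^{-k/4}),\qquad-\sum_kk\,b_k=\kappa(X^\circ),\qquad\sum_{|D|=k}q^{-nk}=O_X(1).
\end{equation}
The third estimate holds because its left side is at most the $k$-th coefficient of the reciprocal of (\ref{zeta}).

\section{Preliminary lemmas}\label{pre}

In this section and the next, $\Bbbk$ is an algebraically closed field, $R=\Bbbk[[t]]$ and $K=\Bbbk(\!(t)\!)$. Sheaves are constructible $\QQ_\ell$-sheaves, functors are derived, and Tate twists are omitted. We write $\Psi$ for the nearby cycles functor of an $R$-scheme. It commutes with proper pushforward, with smooth pullback, and with tensoring by a local system on the $R$-scheme.

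We measure a bounded complex $L$ on a variety by
$$\tau(L):=\max_i\big(i+2\dim\supp\mathcal H^iL\big).$$
Restriction to a subvariety does not increase $\tau$, and $\tau(L\boxtimes L')\le\tau(L)+\tau(L')$.

\begin{lemma}\label{tau}
\begin{enumerate}[label=(\roman*)]
\item $\tau(g_!L)\le\tau(L)$ for every morphism $g$. In particular, $L$ has no compactly supported cohomology above degree $\tau(L)$.
\item $\tau(\Psi L)\le\tau(L)$.
\item If $\cG$ is a sheaf on $\PP^r_K$ and $T\subset\PP^r_\Bbbk$ is closed, then $\tau(\Psi\cG|_T)\le r+\dim T$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $L$ is a sheaf, with support of dimension $x$. At a point where $R^ig_!L$ is nonzero, the fiber of the support has dimension at least $i/2$. Such points form a set of dimension at most $x-i/2$, which gives (i). The functor $\Psi$ is right exact for the perverse $t$-structure \cite[4.4.2]{BBD}, so that $\dim\supp R^i\Psi L\le x-i$. This gives (ii). It also gives (iii), since $i+2\min(\dim T,r-i)\le r+\dim T$.
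\end{proof}

Let $P=\PP^r$, let $\check P$ be the dual projective space, and let $\Omega\subset P\times\check P$ be the complement of the incidence variety, with projections $p$ and $\check p$. For a complex $L$ on $\check P$, put $\Rad(L):=p_!\check p^*L$.

\begin{lemma}\label{radon}
\begin{enumerate}[label=(\roman*)]
\item $\Psi\Rad(L)\cong\Rad(\Psi L)$ for $L$ on $\check P_K$.
\item Let $\cE$ be a sheaf on $P_\Bbbk$ such that $H^i_c(P_\Bbbk\setminus H;\cE)=0$ for all hyperplanes $H$ and all $i>x$. Then $H^i(P_\Bbbk;\cE\otimes\Rad(L))=0$ for $i>x+\tau(L)$.
\item Let $l_1,\dots,l_b$ be linear forms on $P$ whose coefficients are regular functions on a variety $Q$. Let $Y\subset Q\times P$ be the locus where they do not all vanish, with projection $g:Y\to P$. Then $g_!\QQ_\ell\cong\Rad(L)$ for some $L$ with $\tau(L)\le2\dim Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $P\times\check P$ and the incidence variety are smooth over $\check P$ and proper over $P$. So (i) follows from the excision triangle.

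By the projection formula, the group in (ii) is $H^i(\check P;\check p_!p^*\cE\otimes L)$. By hypothesis $\check p_!p^*\cE$ lies in degrees at most $x$, and Lemma \ref{tau}(i) applies.

For (iii) we may assume $b\ge1$. Let $J\subset Q\times\PP^{b-1}$ be the set of $(y,[a_1:\dots:a_b])$ for which $\sum a_il_i(y)$ is a nonzero linear form, and let $h:J\to\check P$ be the evident map. Then $J\times_{\check P}\Omega\to Y$ is a bundle of affine spaces of dimension $b-1$. Hence we can take $L=h_!\QQ_\ell[2b-2]$, and $\tau(L)\le2\dim J-(2b-2)\le2\dim Q$.
\end{proof}

Next we describe the small systems that appear in the degeneration. Fix $s\ge5$ and put $e:=n!\,s^n$. Let $W$ be the space of $n$-tuples of polynomials in $y_1,\dots,y_n$ of degree at most $s$ in each variable. Let $W^\reg$ consist of the tuples whose zero scheme in $(\PP^1)^n$ is a set of $e$ reduced points of the torus $\mathbb G_m^n$. By Bertini's theorem this is a dense open cone. Each $\mu\vdash e$ gives a local system $\VV_\mu$ on it. Let $W^\circ\subset W$ be the subspace of tuples having all exponents in $[1,s-1]^n$.

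\begin{lemma}\label{cell}
Let $E$ be a coset of $W^\circ$ in $W$, and let $\xi:E\cap W^\reg\to\Aff^1$ be the restriction of an affine-linear function on $E$. If $\mu\ne(e)$, then $\tau(\xi_!\VV_\mu)\le2\dim E-1$.
\end{lemma}
\begin{proof}
We may assume that $E$ meets $W^\reg$. Elements of $W^\circ$ vanish on $(\PP^1)^n\setminus\mathbb G_m^n$, so no member of $E$ has a zero there. Thus $I=\{(y,g)\in\mathbb G_m^n\times E:g(y)=0\}$ is finite and flat of degree $e$ over $E$. Since $s\ge5$, members of $E$ realize arbitrary $1$-jets at any two distinct points of the torus, and arbitrary $2$-jets at any one point.

It follows that $I$ is smooth and that $I\times_EI$ minus the diagonal is irreducible. So the monodromy group is $2$-transitive. It also follows that the pairs $(y,g)\in I$ with $\det dg(y)=0$ form an irreducible variety of dimension $\dim E-1$. Let $\Delta\subset E$ be its image. The members with two degenerate zeros have codimension at least two, and a zero of length two is realized by a suitable $2$-jet. Hence a general member of $\Delta$ has one zero of length two and $e-2$ simple zeros. Since $I$ is smooth, the local monodromy at such a member is a transposition. The monodromy group is therefore $S_e$.

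If $\xi$ is constant we are done, since $\VV_\mu$ has no coinvariants and so no $H_c^{2\dim E}$. Suppose that $\xi$ is not constant. Then it is not constant on $\Delta$. Indeed, for every $y$ the set $\Delta$ contains a translate of the subspace of $W^\circ$ with zero $1$-jet at $y$, and two such subspaces span $W^\circ$.

The monodromy group of the geometric generic fiber of $\xi$ is a normal subgroup $G\subset S_e$, and the cover with group $S_e/G$ is generically the pullback by $\xi$ of a cover of the line. That pullback is unramified at a general point of $\Delta$. So $G$ contains a transposition, and $G=S_e$. Consequently $R^{2\dim E-2}\xi_!\VV_\mu$ has finite support. The higher direct images vanish, and the bound follows.
\end{proof}

\section{Proof of Theorem \ref{van}}\label{secvan}

Choose $s\ge5$ so that $e=n!\,s^n\ge4/\eps$, and put
$$\eta:=\frac{\eps}{48ne},\qquad\delta:=\frac{\eta}{2^{n+1}e}.$$
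The proof has five steps.

\medskip
\noindent\textbf{Step 1.} We pack the exponents of $V_{d-1}$ with cubes.

Fix a smooth point $o\in X^\circ$ and local coordinates $z_1,\dots,z_n\in V_1$ at $o$. The \emph{initial exponent} of a nonzero function is the lexicographically least exponent in its Taylor series at $o$. Let $\Gamma_j\subset\NN^n$ be the set of initial exponents of $V_j$, so that $\#\Gamma_j=\dim V_j$. Put $\Gamma=\Gamma_{d-1}$, and choose a basis $(v_\alpha)_{\alpha\in\Gamma}$ of $V_{d-1}$ in which $v_\alpha$ has initial term $z^\alpha$.

Multiplication by monomials shows that $\Gamma_{d-1-ns}+\{0,\dots,s\}^n\subset\Gamma$. Some residue class $\bar\beta$ modulo $s\ZZ^n$ contains at least $s^{-n}\dim V_{d-1-ns}\sim N/e$ elements of $\Gamma_{d-1-ns}$. So for large $d$ we can choose $M$ cubes $\sigma=\beta_\sigma+[0,s]^n$, with distinct corners $\beta_\sigma\in\bar\beta$ and with all lattice points in $\Gamma$, where
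$$(1-\eta)N\le eM\le N.$$
We call these cubes \emph{cells}. An interior point of one cell lies in no other cell. Define
$$\hgt(\alpha):=\sum_{i=1}^n\ \sum_{j\ge0,\ j\equiv\bar\beta_i\bmod s}\max(0,\alpha_i-j).$$
This function is convex and vanishes at $0$. For each cell there are $a_\sigma\in\ZZ^n$ and $b_\sigma\in\NN$ such that
\begin{equation}\label{convex}
\hgt(\alpha)\ge a_\sigma\cdot\alpha-b_\sigma,\qquad\text{with equality exactly when }\alpha\in\sigma.
\end{equation}
Different cells have different $a_\sigma$. Put $\omega=(x^n,x^{n-1},\dots,x)$ and $w_\sigma=\omega-a_\sigma$. We take the integer $x$ so large that each $w_\sigma$ has positive entries, and that $w_\sigma\cdot\alpha'>w_\sigma\cdot\alpha$ whenever $\alpha\in\Gamma$ and $\alpha'\in\NN^n$ is lexicographically greater than $\alpha$.

\medskip
\noindent\textbf{Step 2.} We construct the degeneration.

Give $P=\PP^r$ the homogeneous coordinates $c_*\in\Aff^1$ and $c_\alpha\in\Aff^n$ for $\alpha\in\Gamma$, and put
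$$f_c:=c_*tF+\sum_{\alpha\in\Gamma}c_\alpha\,t^{\hgt(\alpha)-\omega\cdot\alpha}v_\alpha.$$
The map $c\mapsto f_c/(c_*t)$ identifies $\{c_*\ne0\}\subset P_K$ with $A_K$. Let $j:A_K\to P_K$ be the inclusion.

Choose an affine neighborhood $X'$ of $o$ on which $z:X'\to\Aff^n$ is \'etale and $z^{-1}(0)=\{o\}$. For a cell $\sigma$, let $X_\sigma$ be the pullback of $X'$ along the map $\mathbb G^n_{m,R}\to\Aff^n$ given by $z_i=t^{w_{\sigma,i}}y_i$. It is smooth over $R$, its generic fiber is open in $X^\circ_K$, and its special fiber is $\mathbb G_m^n$. By the choice of $\omega$, the function $t^{-w_\sigma\cdot\alpha}v_\alpha$ is regular on $X_\sigma$ and reduces to $y^\alpha$. By (\ref{convex}), the system $t^{b_\sigma}f_c$ is regular on $X_\sigma$ and reduces modulo $t$ to
$$\sum_{\alpha\in\sigma}c_\alpha y^\alpha=y^{\beta_\sigma}g_\sigma(c),\qquad\text{where }g_\sigma(c)\in W.$$

Say that $\sigma$ is \emph{bad} at $c\in P_\Bbbk$ if $g_\sigma(c)\notin W^\reg$. This is a closed condition. For a set $B$ of cells, let $P_B\subset P_\Bbbk$ be the locally closed set on which $B$ is the set of bad cells. Let $T$ be the closed set on which at least $\eta M$ cells are bad. The cells fall into $2^n$ families of pairwise disjoint cubes, according to $\beta_\sigma$ modulo $2s$, and disjoint cells involve disjoint sets of coordinates. Hence
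\begin{equation}\label{T}
\dim T\le r-2^{-n}\eta M\le r-\delta N.
\end{equation}

\medskip
\noindent\textbf{Step 3.} We split off most of the solutions near each remaining stratum.

Fix $B$ with $\#B<\eta M$, and put $\rho:=N-e(M-\#B)$. Then $0\le\rho\le2\eta N$.

\begin{claim}\label{split}
There are an \'etale map $O\to P_R$, which is an isomorphism over $P_B$, and finite \'etale covers $Z_\sigma\to O$ of degree $e$ for $\sigma\notin B$, with the following properties. Over $P_B$, the cover $Z_\sigma$ is the zero scheme of $g_\sigma(c)$. Over $O_A:=O\times_{P_R}A_K$, the pullback of $\cZ$ is a disjoint union
$$Z'\sqcup\bigsqcup_{\sigma\notin B}Z_\sigma,$$
and the fibers of $Z'$ have at most $\rho$ points.
\end{claim}
\begin{proof}
In the zero scheme of $t^{b_\sigma}f_c$ in $X_\sigma\times_RP_R$, let $I_\sigma$ be the open subset which is \'etale over $P_R$. Let $O'$ be the scheme parametrizing a point of $P_R$ together with an $e$-element subset of the fiber of $I_\sigma$ for each $\sigma\notin B$. It is \'etale over $P_R$ and carries tautological covers $Z_\sigma$. Over $P_B$ these fibers have exactly $e$ points, so $O'\to P_R$ is an isomorphism there.

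Let $\sigma\ne\sigma'$. After exchanging them if necessary, $w_{\sigma,i}>w_{\sigma',i}$ for some $i$. If points of $Z_\sigma$ and $Z_{\sigma'}$ in the generic fiber give the same point of $X$, then their coordinates satisfy $t^{w_{\sigma,i}-w_{\sigma',i}}y_i=y_i'$. This equation defines a closed subset of $Z_\sigma\times_{O'}Z_{\sigma'}$ which misses the special fiber. Its image in $O'$ is closed. We obtain $O$ by removing these images for all pairs of cells.

Over $O_A$, the map from $\bigsqcup Z_\sigma$ to the pullback of $\cZ$ is finite, \'etale and injective on geometric points. It is therefore an open and closed immersion. The last assertion holds since $|Z(f)|\le N$.
\end{proof}

We can now prove part (c). Every system in the image of $O_A$ has at least $N-\rho>N/2$ solutions, and the image of $O$ is an open neighborhood of $P_B$ in $P_R$. Consider the closure in $P_R$ of the locus in $A_K$ where $|Z(f)|\le N/2$. Its special fiber misses all these $P_B$, so it lies in $T$. That fiber has the same dimension as the locus itself, and (c) follows from (\ref{T}).

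\medskip
\noindent\textbf{Step 4.} We decompose the coefficients.

Let $\cG$ be one of two sheaves on $A$: the extension by zero of $\VV_\ld$, where $\ld$ has at least $\eps N$ parts, or $\wedge^k\cF$, where $k\ge\eps N$. By Poincar\'e duality on $U$, parts (a) and (b) both assert that
\begin{equation}\label{goal}
H^i_c(A;\cG)=H^i(P_\Bbbk;\Psi j_!\cG)=0\qquad\text{for }i>2r-\delta N.
\end{equation}

\begin{claim}\label{summand}
On $O_A$, the sheaf $\cG$ is a direct summand of a finite sum of sheaves $\cE\otimes\cF^{\otimes a}$. Here $a\le3\rho$ and $\cE=\bigotimes_{\sigma\notin B}\VV_{\mu_\sigma}$, where $\VV_{\mu_\sigma}$ is the local system on $O$ attached to $Z_\sigma$ and a partition $\mu_\sigma\vdash e$. Moreover the set $\Sigma=\{\sigma\notin B:\mu_\sigma\ne(e)\}$ has at least $\eps N/(2e)$ elements.
\end{claim}
\begin{proof}
By Claim \ref{split}, $\cF=\cF'\oplus\bigoplus_\sigma\cF_\sigma$ on $O_A$, and the stalks of $\cF'$ have dimension at most $\rho$.

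The sheaf $\wedge^k\cF$ is a sum of terms $\wedge^a\cF'\otimes\bigotimes_\sigma\wedge^{k_\sigma}\cF_\sigma$ with $a\le\rho$ and $a+\sum k_\sigma=k$. The first factor is a summand of $\cF^{\otimes a}$. The constituents of the $k_\sigma$-th exterior power of the permutation representation of $S_e$ are hooks with at least $k_\sigma$ parts.

For $\VV_\ld$, restrict the representation to $S_\rho\times\prod_\sigma S_e$. By the Littlewood--Richardson rule, in each constituent the partitions $\mu\vdash\rho$ and $\mu_\sigma\vdash e$ together have at least as many parts as $\ld$. Over $U$, the local system attached to $Z'$ and $\mu$ is a summand of $\cF'^{\otimes\rho}$. The sheaf $(\wedge^\rho\cF')^{\otimes2}$ is constant of rank one over $U$ and zero elsewhere. So the extension by zero of that local system is a summand of $\cF'^{\otimes\rho}\otimes(\wedge^\rho\cF')^{\otimes2}$, and hence of $\cF^{\otimes3\rho}$.

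In both cases the $\mu_\sigma$ have at least $\eps N-\rho$ parts in total. They also have at most $M+e\,\#\Sigma$ parts. The claim follows because $\rho$ and $M$ are at most $\eps N/4$.
\end{proof}

Since $\cE$ is a local system on all of $O$, we conclude that $(\Psi j_!\cG)|_{P_B}$ is a summand of a sum of complexes
\begin{equation}\label{pieces}
\cE|_{P_B}\otimes(\Psi j_!\cF^{\otimes a})|_{P_B}.
\end{equation}
Let $\cE_B$ be the extension by zero of $\cE|_{P_B}$ to $P_\Bbbk$.

\begin{claim}\label{kunneth}
$H^i_c(P_\Bbbk\setminus H;\cE_B)=0$ for every hyperplane $H$ and all $i>2r+2-\#\Sigma$.
\end{claim}
\begin{proof}
Pull $\cE_B$ back to $\Aff^{r+1}\setminus\{0\}$ and extend it by zero to a sheaf $\widetilde\cE$ on $\Aff^{r+1}$. If $H=\{\xi=0\}$, then $P_\Bbbk\setminus H$ is identified with the affine hyperplane $\{\xi=1\}$.

Write $\Aff^{r+1}=(W^\circ)^\Sigma\times\Aff^{r'}$, where the first factor consists of the coordinates $c_\alpha$ with $\alpha$ interior to a cell of $\Sigma$. Let $\xi_\sigma$ be the restriction of $\xi$ to the $\sigma$-th copy of $W^\circ$, and put
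$$\Xi:=\big((\xi_\sigma)_{\sigma\in\Sigma},\mathrm{id}\big):(W^\circ)^\Sigma\times\Aff^{r'}\to\Aff^\Sigma\times\Aff^{r'}.$$
Fix a point of $\Aff^{r'}$. Over this point $g_\sigma(c)$ is constant for $\sigma\notin\Sigma$, while for $\sigma\in\Sigma$ the $g_\sigma(c)$ range independently over cosets $E_\sigma$ of $W^\circ$. So on this fiber $\widetilde\cE$ is a sum, possibly empty, of copies of the extension by zero of $\boxtimes_{\sigma\in\Sigma}\VV_{\mu_\sigma}$ from $\prod(E_\sigma\cap W^\reg)$. By Lemma \ref{cell} and the K\"unneth formula, the restriction of $\Xi_!\widetilde\cE$ over our point has $\tau\le(2\dim W^\circ-1)\#\Sigma$. As this holds over every point of $\Aff^{r'}$,
$$\tau(\Xi_!\widetilde\cE)\le(2\dim W^\circ-1)\#\Sigma+2r'=2r+2-\#\Sigma.$$
The hyperplane $\{\xi=1\}$ is the preimage under $\Xi$ of a closed set. We restrict $\Xi_!\widetilde\cE$ to that set and apply Lemma \ref{tau}(i).
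\end{proof}

\medskip
\noindent\textbf{Step 5.} We bound the effect of the second factor in (\ref{pieces}).

Let $Q=(X^\circ_K)^a$. For $(x_1,\dots,x_a)\in Q$, the entries of $f_c(x_1),\dots,f_c(x_a)$ are linear forms in $c$. Let $Y_1\subset Q\times P_K$ be the locus where they do not all vanish, and let $Y_2=Y_1\cup\{c_*\ne0\}$. Then $Y_2\setminus Y_1$ is the $a$-fold fiber power of $\cZ$ over $A_K$. Lemma \ref{radon}(iii) gives a triangle
$$\Rad(L_1)\to\Rad(L_2)\to j_!\cF^{\otimes a}\xrightarrow{+1},\qquad\tau(L_1),\ \tau(L_2)\le2na\le12n\eta N=\frac{\eps N}{4e}.$$
Apply $\Psi$ to this triangle, using Lemma \ref{radon}(i) and Lemma \ref{tau}(ii), and tensor with $\cE_B$. By Claim \ref{kunneth} and Lemma \ref{radon}(ii), the complex (\ref{pieces}) has no compactly supported cohomology above degree
$$2r+2-\frac{\eps N}{2e}+\frac{\eps N}{4e},$$
which is at most $2r-\delta N$ for large $d$.

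Thus $H^i_c(P_B;\Psi j_!\cG)=0$ for $i>2r-\delta N$ whenever $\#B<\eta M$. The same holds on $T$, by (\ref{T}) and Lemma \ref{tau}(iii). These sets stratify $P_\Bbbk$, so (\ref{goal}) follows by excision. This proves Theorem \ref{van}.\qed

\section{Proof of Theorem \ref{pnt}}\label{secpnt}

From now on $X$ is defined over $\fq$, where $q=p^a$.

\subsection{The number of eigenvalues}

Bounds that ignore the action of $S_k$ on the $k$-th fiber power of $\cZ$ have size $N^{O(N)}$, which is too large for fixed $q$. We gain a factor of about $k!$ by running Dwork's method equivariantly.

Let $G$ be a group of permutations of variables $z_1,\dots,z_b$, let $\chi:G\to\{\pm1\}$ be a character, and let $\Phi\in\fq[z_1,\dots,z_b]$ be $G$-invariant. Give the variables positive rational weights, invariant under $G$, and write $w(u)$ for the weight of $z^u$. Assume that all monomials of $\Phi$ have weight at most $1$. For a nontrivial character $\mathbf e:\ff_p\to\overline\QQ_p^\times$, put
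$$a_\nu:=\frac1{\#G}\sum_{g\in G}\chi(g)\sum_{z\in\overline{\ff}_q^{\,b},\ z^{q^\nu}=gz}\mathbf e\big(\Tr_{\ff_{q^\nu}/\ff_p}\Phi(z)\big).$$

\begin{lemma}\label{dwork}
Suppose that $a_\nu=\sum_jn_j\ld_j^\nu$, with finitely many distinct $\ld_j\in\overline\QQ_p^\times$ and integers $n_j$. Then
$$\sum_j|n_j|\,2^{-\ord_q\ld_j}\le2^b\sum_{u\in\NN^b/G}2^{-w(u)}.$$
\end{lemma}
\begin{proof}
We use Dwork's splitting function \cite{Dw}. This is a power series $\theta(T)=\sum\theta_iT^i$ with $\theta_i\in\gamma^i\ZZ_p$, where $\gamma\in\QQ_p(\zeta_p)$ has $\ord_p\gamma=1/(p-1)$. For every $h$ and every $x\in\ff_{p^h}$, with Teichm\"uller lift $\hat x$, it satisfies $\prod_{i<h}\theta(\hat x^{p^i})=\mathbf e(\Tr_{\ff_{p^h}/\ff_p}x)$. Write $\Phi=\sum\Phi_vz^v$ and put
$$H:=\prod_v\theta(\hat\Phi_vz^v)=\sum_uH_uz^u,\qquad H^{(\nu)}:=\prod_v\prod_{i<a\nu}\theta\big((\hat\Phi_vz^v)^{p^i}\big).$$
Then $\ord_pH_u\ge w(u)/(p-1)$. If $z^{q^\nu}=gz$, then the $q^\nu$-th power map permutes the values $\Phi_vz^v$. Grouping them into orbits gives $H^{(\nu)}(\hat z)=\mathbf e(\Tr\Phi(z))$.

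We work over the compositum of the unramified extension of $\QQ_p$ of degree $a$ and a totally ramified extension containing all $\gamma^{w(u)}$. Let $\varphi$ be the Frobenius automorphism that fixes the latter. Let $\mathcal B^i$ be the Banach space with orthonormal basis
$$\gamma^{w(u)}z^u\bigwedge_{l\in I}\frac{dz_l}{z_l},\qquad u\in\NN^b,\quad I\subset\supp u,\quad\#I=i.$$
The group $G$ permutes this basis up to sign. So the $\chi$-isotypic subspace $\mathcal B^i_\chi$ has an orthonormal basis of signed orbit sums, with at most one for each orbit of pairs $(u,I)$. Let $w_1\le w_2\le\cdots$ be the values of $w(u)$ on this basis.

Let $\psi_p$ send $z^u$ to $z^{u/p}$ if $p$ divides $u$ and to $0$ otherwise, leaving the forms $dz_l/z_l$ unchanged. The semilinear operator $\alpha_1=\varphi^{-1}\circ\psi_p\circ H$ acts on $\mathcal B^i$ and commutes with $G$. Its matrix entry from $u$ to $u'$ has $p$-adic order at least
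$$\frac{w(pu'-u)+w(u)-w(u')}{p-1}=w(u').$$
The same bound holds in the basis of orbit sums. Hence the linear operator $\alpha=\alpha_1^a$ is completely continuous, and $\wedge^h\alpha$ has norm at most $q^{-(w_1+\dots+w_h)}$ on $\wedge^h\mathcal B^i_\chi$. So the $q$-adic Newton polygon of $\det(1-T\alpha\mid\mathcal B^i_\chi)$ lies on or above the polygon with slopes $w_1,w_2,\dots$; see \cite{Ser} for these determinants. Since $2^{-x}$ is convex and decreasing, the majorization inequality gives
\begin{equation}\label{newton}
\sum_\ld2^{-\ord_q\ld}\le\sum_h2^{-w_h},
\end{equation}
where $\ld$ runs over the nonzero eigenvalues of $\alpha$ on $\mathcal B^i_\chi$, with multiplicity.

Next put $Q=q^\nu$ and $\psi_Q=\psi_p^{a\nu}$. We claim that for every $g\in G$ and $v\in\NN^b$,
\begin{equation}\label{trace}
\sum_{z^Q=gz}\hat z^v=\sum_{i=0}^b(-1)^iQ^{b-i}\Tr(g^*\circ\psi_Q\circ z^v\mid\mathcal B^i).
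\end{equation}
Both sides are products over the cycles of $g$, so we may assume that $g$ is a $b$-cycle. The nonzero solutions of $z^Q=gz$ then lift to the character group of $\ZZ^b/(Q-g)\ZZ^b$, which has order $Q^b-1$. So the left side is $Q^b$ if $v=0$, is $Q^b-1$ if $0\ne v\in(Q-g)\ZZ^b$, and is $0$ otherwise. On the right side, a diagonal entry occurs only when the vector $(Q-g)^{-1}v=\sum_{l\ge0}Q^{-l-1}g^lv$ is integral. This vector is zero if $v=0$ and has positive entries otherwise. The set $I$ must be $g$-stable. The empty set contributes $Q^b$, and the full set, which is allowed only if $v\ne0$, contributes $(-1)^b\sgn(g)=-1$. This proves (\ref{trace}).

We have $\alpha^\nu=\psi_Q\circ H^{(\nu)}$. Applying (\ref{trace}) to each term of $H^{(\nu)}$ and averaging over $g$, we find
$$a_\nu=\sum_i(-1)^iq^{(b-i)\nu}\Tr(\alpha^\nu\mid\mathcal B^i_\chi).$$
So $\prod_j(1-\ld_jT)^{n_j}$ is the alternating product of the entire functions $\det(1-q^{b-i}T\alpha\mid\mathcal B^i_\chi)$. Each $\ld_j$ therefore occurs at least $|n_j|$ times among their reciprocal zeros. The lemma follows by summing (\ref{newton}) over $i$, because at most $2^b$ orbits of pairs $(u,I)$ lie over an orbit of $u$.
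\end{proof}

\begin{prop}\label{complexity}
There is a constant $C$, depending only on $n$, such that for large $d$ and $0\le k,l\le N$, the sequence $\nu\mapsto\sum_{f\in A(\ff_{q^\nu})}m_k(f)m_l(f)$ has length at most $C^N$.
\end{prop}
\begin{proof}
\textbf{Step 1.} We choose equations for the strata of a stratification of $X^\circ$.

Let $Y\subset X^\circ$ be an integral closed subscheme of dimension $j$. For a suitable large $h$ there are $T_1,\dots,T_j\in V_h$ whose homogenizations have no common zero on $\overline Y\cap X_\infty$. After adding elements of $V_{h-1}$, we may assume that they are local coordinates at a smooth closed point of $Y$. They define a finite separable map $Y\to\Aff^j$ of degree $y=h^j\deg Y$. Choose a regular function $T_{j+1}$ generating the extension of function fields. Let $\phi(T_1,\dots,T_{j+1})$ be its minimal polynomial, and $\Delta(T_1,\dots,T_j)$ its discriminant. The dense open set $Y'=\{\Delta\ne0\}$ of $Y$ is defined in $\Aff^{j+2}$ by $\phi=T_{j+2}\Delta-1=0$.

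The homogeneous coordinate ring of $\overline Y$ is finite over the subring generated by $x_0$ and the homogenizations of $T_1,\dots,T_j$. Also $\Delta$ multiplies $\mathcal O(Y)$ into $\fq[T_1,\dots,T_{j+1}]$. So for large $d$ and $v\in V_d$, the function $\Delta v$ on $Y$ is a polynomial of degree at most $d/h+O_Y(1)\le2d/h$ in $T_1,\dots,T_j$, and of degree less than $y$ in $T_{j+1}$. With $n+2$ new variables $\zeta,\zeta',\zeta_1,\dots,\zeta_n$, put
$$\Phi_Y:=\zeta\phi+\zeta'(T_{j+2}\Delta-1)+\sum_{i=1}^n\zeta_i\,\Delta f_i.$$
This is a polynomial in the $r$ coordinates of $f\in A$ and in a \emph{block} of $j+n+4$ further variables. Give $T_1,\dots,T_j$ the weight $h/(8d)$, give $T_{j+1}$ the weight $1/(4y)$, and give all other variables the weight $1/4$. For large $d$, every monomial of $\Phi_Y$ has weight at most $1$. Since $(1-2^{-w})^{-1}\le2/w$ for $0<w\le1$, the sum of $2^{-w(u)}$ over the monomials in one block is
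$$\Theta_Y\le8^{j+n+4}(2d/h)^jy\le2^{7n+12}d^j\deg Y.$$

By Noetherian induction, $X^\circ$ is a disjoint union of finitely many such sets $Y'$, chosen independently of $d$. Only one has dimension $n$. Hence $\sum_Y\Theta_Y\le2^{7n+13}N$ for large $d$.

\smallskip
\noindent\textbf{Step 2.} We apply Lemma \ref{dwork}.

For a finite set $Z$ with a permutation $\Frob$, the trace on $\wedge^k\QQ^Z$ is the average over $g\in S_k$ of $\sgn(g)\,\#\{x\in Z^k:\Frob\,x=gx\}$. We apply this to the sets $Z(f)\cap Y'$. Up to sign, our sequence becomes a sum of $(N+1)^{O_X(1)}$ sequences, one for each pair of decompositions $k=\sum k_Y$ and $l=\sum l_Y$, of the form
$$a'_\nu=\frac1{\#G}\sum_{g\in G}\sgn(g)\,\#\{x\in\mathcal Y(\overline{\ff}_q):\Frob^\nu x=gx\},\qquad G=\prod_Y(S_{k_Y}\times S_{l_Y}).$$
Here $\mathcal Y$ parametrizes $f\in A$ together with $k_Y+l_Y$ ordered points of $Z(f)\cap Y'$ for each $Y$, so $\dim\mathcal Y\le r$. By the Grothendieck--Lefschetz trace formula, $a'_\nu=\sum n_j\ld_j^\nu$, where the $n_j$ are integers and the $\ld_j$ are eigenvalues of Frobenius on $H^*_c(\mathcal Y)$. By Deligne \cite[\S3.3]{Del}, these are algebraic integers with $\ld_j\overline{\ld_j}=q^{i}$ for some $i\le2r$. So $\ord_q\ld_j\le2r$ under any embedding in $\overline\QQ_p$.

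Let $\Phi$ be the sum of $k_Y+l_Y$ copies of $\Phi_Y$ for each $Y$, where all copies share $f$ and each has its own block. Summing over the variables $\zeta$, in which $\Phi$ is linear, shows that the sequence of Lemma \ref{dwork} is $a_\nu=q^{(n+2)(k+l)\nu}a'_\nu$. There are $b\le r+(4n+8)N$ variables.

An orbit of monomials consists of a monomial in the coordinates of $f$ and, for each $Y$, two multisets of block monomials, of sizes $k_Y$ and $l_Y$. The sum of $2^{-w}$ over multisets of size $k_Y$ is at most
$$2^{k_Y}\prod_u\big(1-2^{-w(u)-1}\big)^{-1}\le2^{k_Y}\exp(\Theta_Y).$$
Lemma \ref{dwork} therefore gives
$$\sum|n_j|\le2^{2r+(2n+4)N}\cdot2^b\cdot8^r\cdot2^{k+l}\exp\Big(2\sum_Y\Theta_Y\Big).$$
Since $r\le2N$ for large $d$, the proposition follows.
\end{proof}

\subsection{Small sets of solutions}

In this subsection $f$ is uniformly random in $A(\fq)$ and $d$ is large. We will prove the following estimate, in which $D$ runs over finite Galois-stable subsets of $X^\circ(\overline{\ff}_q)$.

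\begin{prop}\label{level}
There are $0<\eps\le1$, $c_3>0$ and $q_1$, depending only on $n$, such that for $q\ge q_1$,
$$\sum_{|D|\le\eps N}\Big|\Prob\big(D\subset Z(f)\big)-q^{-n|D|}\Big|=O_X(Nq^{-c_3d}).$$
\end{prop}

For a closed set $Y$ of $X^\circ$ over $\overline{\ff}_q$, let $h_Y(j)$ be the dimension of the restriction of $V_j\otimes\overline{\ff}_q$ to $Y$. Then $h_Y(j)\ge\min(|Y|,j+1)$. If $Y$ is defined over $\fq$, then each $f_i$ vanishes on $Y$ with probability at most $q^{-h_Y(d-1)}$.

Call a finite set $D$ \emph{free} if $h_D(d-1)=|D|$. Free sets contribute nothing to the sum above. Call $D$ a \emph{core} if no element of $V_{d-1}\otimes\overline{\ff}_q$ is nonzero at exactly one point of $D$. A nonempty core has more than $d$ points. Put $d'=\lfloor(d-1)/2\rfloor$.

\begin{lemma}\label{hilbert}
If $D\subset Z(f)$ for some $f\in A$, then $h_D(d')\ge c_1|D|$, where $c_1=(4n+4)^{-n}$.
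\end{lemma}
\begin{proof}
We work over $\overline{\ff}_q$. The Koszul complex of $F$ is an exact complex of sheaves on the scheme $X_\infty$. For large $j$, the sheaf $\mathcal O_{X_\infty}(j)$ has no higher cohomology and its sections are $V_j/V_{j-1}$. It follows that $V_j\subset V_{j-1}+\sum f_iV_{j-d}$ for $j\ge(n+1)d$. Hence $h_D((n+1)d)=|D|$.

By Noether normalization there are $z_1,\dots,z_n\in V_1$ and finitely many $\phi_i\in V_{j_i}$, independent of $d$, such that each $V_j$ is spanned by the products $z^\alpha\phi_i$ with $|\alpha|+j_i\le j$. Order the products by $|\alpha|+j_i$, then by $i$, and then lexicographically. Call a product \emph{standard} if its restriction to $D$ is not in the span of the restrictions of earlier products. There are $|D|$ standard products, and they all have $|\alpha|\le(n+1)d$. Lowering exponents keeps a product standard. So replacing each entry of $\alpha$ by $\lfloor\alpha_l/(4n+4)\rfloor$ sends standard products to standard products in $V_{d'}$. This map is at most $(4n+4)^n$ to one.
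\end{proof}

\begin{lemma}\label{core}
Let $J,j\ge1$ be integers with $(2J+1)j\le d-1$. Every core $D$ satisfies $h_D(j)\le|D|/J$.
\end{lemma}
\begin{proof}
Regard points as linear functionals on $V_j\otimes\overline{\ff}_q$. They are nonzero and no two are proportional. Choose $D^*\subset D$ maximizing $|D^*|-Jh_{D^*}(j)$. If $D^*=D$, we are done by comparison with the empty set. Otherwise, every $D'\subset D\setminus D^*$ satisfies
$$|D'|\le J\big(h_{D^*\cup D'}(j)-h_{D^*}(j)\big)\le Jh_{D'}(j).$$
Fix $x\in D\setminus D^*$. The first inequality shows that $x$ is not in the span of $D^*$.

The Rado--Horn theorem \cite{Horn} states that a finite set of vectors is a union of $J$ independent sets if every subset has size at most $J$ times its rank. So $D\setminus(D^*\cup\{x\})$ is a union of $J$ independent sets. If $x$ is in the span of one of them, its expansion there has at least two terms, and we can split that set into two parts neither of which spans $x$. We have now covered $D\setminus\{x\}$ by at most $2J+1$ sets, none of which spans $x$. For each of them choose a function of degree at most $j$ that vanishes on it and not at $x$. The product of these functions shows that $D$ is not a core.
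\end{proof}

\begin{lemma}\label{hyp}
Let $G\subset X^\circ$ be the zero set of a nonzero $g\in V_j$, where $1\le j\le d$. Put $\gamma=j\deg X$ and $c_2=c_1/(2n+2)$. If $q\ge4$, then for all $k\ge1$,
$$\sum_{D\subset G,\ |D|=k}q^{-nk}\le2^{k+\gamma}q^{-k}\qquad\text{and}\qquad\Prob\big(|Z(f)\cap G|\ge k\big)\le(2^{\gamma+1}+n)q^{-c_2k}.$$
\end{lemma}
\begin{proof}
The affine variety $G$ has dimension at most $n-1$ and degree at most $\gamma$, so $\#G(\ff_{q^\nu})\le\gamma q^{(n-1)\nu}$. Its zeta function is thus bounded coefficientwise by $(1-q^{n-1}u)^{-\gamma}$, which gives the first inequality.

For the second we use a selection procedure. Let $Y$ and $E$ be closed sets over $\fq$, with $E$ irreducible over $\fq$, and suppose that $h_{Y\cup E}(d')>h_Y(d')$. Then some $v\in V_{d'}$ vanishes on $Y$ and not on $E$, and the subspace $vV_{d'}$ shows that $h_{Y\cup E}(d-1)\ge h_Y(d-1)+h_E(d')$. So from any finite family of irreducible closed sets with union $Y$, we can select $E_1,\dots,E_l$ one at a time so that their union $Y'$ satisfies
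\begin{equation}\label{greedy}
h_{Y'}(d')=h_Y(d'),\qquad h_{Y'}(d-1)\ge h_{E_1}(d')+\dots+h_{E_l}(d').
\end{equation}

Put $G_i=G\cap\{f_1=\dots=f_i=0\}$. At a point of $G_n$, the local dimension cannot drop at all $n$ steps. So each closed point of $G_n$ lies, for some $i$, on a component of $G_{i-1}$ on which $f_i$ vanishes identically. Assign the point to class $0$ if its degree is at most $d'$, and to such a class $i$ otherwise. If $|G_n|\ge k$, then some class contains at least $k/(n+1)$ geometric points. By Lemma \ref{hilbert}, that class has $h(d')\ge c_2k$.

Suppose that this is class $0$. Applying (\ref{greedy}) to its closed points gives a free Galois-stable subset of $Z(f)\cap G$ with at least $c_2k$ points. By the first inequality, such a subset exists with probability at most
$$\sum_{l\ge c_2k}2^{l+\gamma}q^{-l}\le2^{\gamma+1}(2/q)^{c_2k}.$$

We need slightly more than this, and it is available: the class has $h(d')\ge c_1k/(n+1)=2c_2k$. With this value the bound becomes $2^{\gamma+1}(2/q)^{2c_2k}\le2^{\gamma+1}q^{-c_2k}$.

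Suppose instead that it is class $i\ge1$. Apply (\ref{greedy}) to the components of $G_{i-1}$ used for that class, each of which has $h(d')\ge d'$. We obtain $l\ge1$ components such that $f_i$ vanishes on their union $Y'$ and
$$h_{Y'}(d-1)\ge\max(ld',2c_2k)\ge ld'/2+c_2k.$$
Condition on $f_1,\dots,f_{i-1}$. By B\'ezout's inequality \cite[Example 12.3.1]{Ful}, $G_{i-1}$ has at most $\gamma d^{i-1}\le N$ components. The probability is therefore at most $q^{-c_2k}\sum_{l\ge1}(Nq^{-d'/2})^l\le q^{-c_2k}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Put
$$J=\lceil2/c_2\rceil,\qquad j_0=\Big\lfloor\frac{d-1}{2J+1}\Big\rfloor,\qquad\eps=\frac1{2\,n!\,(2J+1)^n},\qquad c_3=\frac{c_2}4,\qquad q_1=4^{1/c_3}.$$
Then $\dim V_{j_0}>\eps N$ for large $d$.

Let $d<k\le\eps N$. Let $j\le j_0$ be least with $\dim V_j>k/J$, and fix a subspace $V'\subset V_j$ of dimension $\lfloor k/J\rfloor+1$. By Lemma \ref{core}, every Galois-stable core of size $k$ lies in the zero set $G$ of some nonzero $g\in V'$. Since $n\ge2$, we have $\gamma=j\deg X=O_X(k^{1/2})$. So for large $d$, Lemma \ref{hyp} gives
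\begin{align*}
\sum_{D\subset G,\ |D|=k}\Big(\Prob(D\subset Z(f))+q^{-nk}\Big)&\le\sum_{l\ge k}2^l\Prob\big(|Z(f)\cap G|\ge l\big)+2^{k+\gamma}q^{-k}\\
&\le4^kq^{-c_2k}.
\end{align*}
There are at most $q^{1+c_2k/2}$ choices of $g$. The cores of size $k$ therefore contribute at most $q^{1-c_3k}$, and
\begin{equation}\label{cores}
\sum_{D_0\text{ a core},\ 0<|D_0|\le\eps N}\Big(\Prob(D_0\subset Z(f))+q^{-n|D_0|}\Big)=O_X(q^{-c_3d}).
\end{equation}

For a general $D$, let $D_0$ be the union of the supports of all linear relations among its points, regarded as functionals on $V_{d-1}\otimes\overline{\ff}_q$. Then $D_0$ is a Galois-stable core, and it is empty only if $D$ is free. The values of $f$ on $D\setminus D_0$ are uniformly distributed and independent of its values on $D_0$. So
$$\Prob(D\subset Z(f))-q^{-n|D|}=q^{-n|D\setminus D_0|}\Big(\Prob(D_0\subset Z(f))-q^{-n|D_0|}\Big).$$
We sum over $D_0$ by (\ref{cores}), and over $D\setminus D_0$ by the last estimate in (\ref{main}).
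\end{proof}

\subsection{The proof of Theorem \ref{pnt}}

Take $\eps$, $c_3$ and $q_1$ from Proposition \ref{level}. Take $\delta$ from Theorem \ref{van} for this $\eps$, and $C$ from Proposition \ref{complexity}. Put
$$q_0:=\max(q_1,C^{4/\delta}),\qquad c:=c_3/2.$$
These depend only on $n$. Let $q\ge q_0$, and write $\mathbb E$ for the average over $A(\fq)$. We may assume that $d$ is large.

Let $k>\eps N$. The sheaf $\wedge^k\cF$ has weight zero. By Theorem \ref{van}(b), the trace formula and Deligne's bound \cite[3.3.1]{Del}, the sum of $m_k$ over $A(\ff_{q^\nu})$ is $O(q^{\nu(r-\delta N/2)})$ as $\nu\to\infty$. Proposition \ref{complexity}, with $l=0$, and (\ref{length}) give
$$|\mathbb E\,m_k|\le C^Nq^{-\delta N/2}\le q^{-\delta N/4}.$$
For $k\le\eps N$, we use (\ref{mk}), (\ref{zeta}) and Proposition \ref{level} to get
$$\sum_{k\le\eps N}|\mathbb E\,m_k-b_k|=O_X(Nq^{-c_3d}).$$
Since $N\ge d^2$, these two estimates together with (\ref{Lambda}) and (\ref{main}) give
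\begin{equation}\label{avg}
\mathbb E\,\Lambda=\kappa(X^\circ)+O_X(q^{-cd}).
\end{equation}

It remains to remove the systems that have one closed point but are not prime. We have $m_N(f)=-1$ if $f$ is prime, and $m_N(f)=0$ if $|Z(f)|<N$. Hence
$$\Lambda-N\cdot1_{\mathrm{prime}}=\Lambda\cdot(1+m_N).$$
By Section \ref{why}, this function is supported where $|Z(f)|\le N/2$. So by Theorem \ref{van}(c), its sum over $A(\ff_{q^\nu})$ is $O(q^{\nu(r-\delta N)})$. By (\ref{Lambda}) and Proposition \ref{complexity}, this sequence has length at most $2N^2C^N$. By (\ref{length}), the average of the function is at most $2N^2q^{-3\delta N/4}$. Subtracting from (\ref{avg}) and dividing by $N$ proves Theorem \ref{pnt}.\qed

\begin{proof}[Proof of Corollary \ref{bertini}]
The forms define a uniformly random element of $V_d^n$. Suppose that they cut out a single reduced closed point. It has degree $N$. For $d\ge2$ it cannot lie in $X_\infty$, because a finite subset of $X_\infty$ cut out by forms of degree $d$ has at most $d^{n-1}\deg X$ points. So the system is monic and prime.

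On a projective scheme of dimension $n-1$, the probability that $n$ random forms of degree $d$ have no common zero tends to the reciprocal of the value of its zeta function at $n$ (\cite[Theorem 1.2]{BK}; see \cite[Theorem B]{BE} for this generality). So the system is monic with probability tending to $\zeta_{X_\infty}(n)^{-1}=\kappa(X)/\kappa(X^\circ)$. The monic systems form a disjoint union of spaces $A(\fq)$, and Theorem \ref{pnt} applies uniformly to all of them.
\end{proof}

\end{document}
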